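\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}

\newtheorem{thm}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ca}{\mathcal{C}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[]{The Sharp Gradient Bound for \\ the Torsion Function in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the best constant in the inequality
$$ \| \nabla u\|_{L^{\infty}(\Omega)} \leq c\, |\Omega|^{1/2}$$
for the torsion function $u$ of a bounded convex domain $\Omega \subset \R^2$. It is $c_* = 0.35812\dots$ and is given by a formula involving the first odd eigenfunction of the half-Laplacian on an interval. Up to similarity there is exactly one extremal domain, and we identify its Riemann map. Its boundary consists of a segment and an analytic arc of positive curvature; it is $C^{1,1/2}$ and no smoother. This solves a problem of Hoskins and Steinerberger. The proof reduces the question to a sharp Nash inequality on the real line. We also obtain (1) a sharp bound on the lifetime of Brownian motion in arbitrary bounded open subsets of a half-plane and (2) the sharp planar Hermite--Hadamard inequality for subharmonic functions in terms of the area.
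\end{abstract}

\maketitle

\section{Introduction and results}

The torsion function of a bounded domain $\Omega \subset \R^2$ is the solution of
\begin{align*}
-\Delta u &= 1 \qquad \mbox{in}~\Omega,\\
u &= 0 \qquad \mbox{on}~\partial \Omega.
\end{align*}
Hoskins and Steinerberger \cite{HS} asked how large $|\nabla u|$ can be on a convex domain of given area, and what the extremal domains look like. We answer both questions.

\begin{thm}[Main Result]\label{main}
Let $c_*$ and $\Omega_*$ be defined by \eqref{cstar} and \eqref{Fstar} below. The torsion function of every bounded convex domain $\Omega \subset \R^2$ satisfies
$$ \| \nabla u \|_{L^{\infty}(\Omega)} \leq c_* \, |\Omega|^{1/2},$$
with equality if and only if $\Omega$ is similar to the convex domain $\Omega_*$. Moreover,
$$ 0.3581261 < c_* < 0.3581284.$$
\end{thm}

The constant and the domain both come from a linear eigenvalue problem in one variable. Let $\Lambda = \sqrt{-d^2/dx^2}$. Its quadratic form on real-valued functions in $H^{1/2}(\R)$ is
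$$ \E(f) = \frac{1}{2\pi}\int_{\R} |\xi| \, |\widehat f(\xi)|^2 d\xi = \frac{1}{2\pi} \iint_{\R^2} \frac{(f(x)-f(y))^2}{(x-y)^2}\, dx\, dy,$$
where $\widehat f(\xi) = \int f(x) e^{-ix\xi} dx$. Let $V$ be the space of those $f \in H^{1/2}(\R)$ that vanish outside $(-1,1)$, and let $\lambda = 2.75475\dots$ be the minimum of $\E(f)/\|f\|_2^2$ over all odd $f \in V \setminus\{0\}$. The minimizer $\psi$ is unique up to a factor and we take it nonnegative on $(0,1)$ (see Lemma \ref{eig}). Then
\begin{equation}\label{cstar}
c_* = \left( \frac{1}{\pi \lambda} \cdot \frac{\int_{-1}^1 \psi(x) \arcsin x \, dx}{\int_{-1}^1 \psi(x)\, x \, dx} \right)^{1/2}.
\end{equation}
We identify $\R^2$ with $\mathbb{C}$, write $\HH$ for the open upper half-plane, and set
\begin{equation}\label{Fstar}
\rho_*(x) = \int_x^{\infty} \psi(t)\, dt, \qquad F_*(z) = \frac{1}{\pi} \int_{-1}^1 \frac{\rho_*(t)}{t-z}\, dt, \qquad \Omega_* = F_*(\HH).
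\end{equation}

\begin{figure}[h!]
\begin{tikzpicture}[scale=5]
\draw[very thick] plot[domain=0:180, samples=120]
({0.5*cos(\x)-0.2073*cos(3*\x)+0.0256*cos(5*\x)-0.001*cos(7*\x)},
 {0.5*sin(\x)-0.2073*sin(3*\x)+0.0256*sin(5*\x)-0.001*sin(7*\x)}) -- cycle;
\filldraw (0,0) circle (0.01cm);
\node at (0,-0.06) {$0$};
\node at (0,0.35) {$\Omega_*$};
\end{tikzpicture}
\caption{The extremal domain, drawn from the approximation of $\psi$ in \S 4. The gradient is largest at the origin.}
\end{figure}

\subsection{Saint Venant theory and earlier bounds.}
In Saint Venant's model of a twisted bar with cross-section $\Omega$, the number $\|\nabla u\|_{L^{\infty}(\Omega)}$ is the largest shear stress. On convex domains, the $P$-function method of Payne and Sperb \cite[Eq. 6.12]{sperb} gives $\|\nabla u\|_{\infty}^2 \leq 2 \|u\|_{\infty}$. Together with symmetrization, this leads to the constant $1/\sqrt{2\pi} = 0.3989\dots$ of Beck et al. \cite{many}, which improved a bound of Lu and Steinerberger \cite{LS}. Hoskins and Steinerberger \cite{HS} proved that the best constant is strictly smaller than $1/\sqrt{2\pi}$, by an unspecified small amount. We know of no better upper bound in the literature.

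In the other direction, \cite{HS} contains an explicit example due to Sweers with ratio about $0.3561$, and a numerically optimized polygon with reported ratio $0.358126008$; see \cite{martinet} for further computations. By Theorem \ref{main}, the value reported for that polygon is below the optimum by less than $3 \cdot 10^{-6}$.

\subsection{The extremal domain.}
It is asked in \cite{HS} whether extremal domains are smooth and whether their curvature vanishes at a single point. Huang \cite{huang} rewrote the problem in terms of the Riemann map. He showed that an extremal domain either fails to be $C^{2+\varepsilon}$ or has infinitely many boundary points of zero curvature, and he raised the question of describing its Riemann map. Burdzy, Ftouhi and Mariano \cite{BFM} proved that extremal domains exist, are $C^1$, and have a boundary segment on which $|\nabla u|$ is maximal. Van den Berg, Bucur and Nahon \cite{BBN} extended these results to all dimensions and showed that some extremal domain has an axis of symmetry. In the plane, Theorem \ref{main} adds uniqueness, and the next result gives the exact regularity.

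\begin{thm}\label{shape}
The map $F_*$ is conformal, and $\Omega_*$ is a bounded convex domain, symmetric about the imaginary axis. Its boundary consists of a closed real segment centered at $0$ and an open real-analytic arc of positive curvature. The boundary is $C^{1,1/2}$, and at the ends of the segment it is not $C^{1,\alpha}$ for any $\alpha > 1/2$. The maximum of $|\nabla u|$ over $\overline{\Omega_*}$ is attained only at $0$.
\end{thm}

\subsection{Lifetime of Brownian motion.}
If $\tau_{\Omega}$ is the exit time of standard Brownian motion started at $p$, then $\mathbb{E}_p \tau_{\Omega} = 2u(p)$. As explained in \cite{HS}, the problem thus amounts to maximizing the lifetime of a particle that starts very close to the boundary. In this formulation convexity can be dropped: it is enough that the domain lies on one side of a line.

\begin{thm}\label{life}
For every bounded open set $\Omega \subset \HH$ and every $p \in \Omega$,
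$$ \mathbb{E}_p \tau_{\Omega} \leq 2 c_* \, |\Omega|^{1/2} \im p.$$
The constant $2c_*$ is optimal.
\end{thm}

\subsection{Hermite--Hadamard inequalities.}
Gradient bounds for $u$ are equivalent to Hermite--Hadamard inequalities for subharmonic functions, an observation of Niculescu and Persson \cite{NP}. Larson \cite{larson} found the sharp inequality with the factor $|\Omega|/|\partial \Omega|$. For the factor $|\Omega|^{1/2}$, studied in \cite{many, HS, LS}, we obtain the following.

\begin{thm}\label{HH}
Let $\Omega \subset \R^2$ be a bounded convex domain and let $f \in C(\overline{\Omega})$ be subharmonic in $\Omega$ and nonnegative on $\partial \Omega$. Then
$$ \int_{\Omega} f \, dx \leq c_* \, |\Omega|^{1/2} \int_{\partial \Omega} f \, d\sigma.$$
The constant $c_*$ is optimal.
\end{thm}

\subsection{Our Approach.}
Place the domain in $\HH$ so that it touches the real axis at the origin, and parametrize it by a conformal map $F:\HH \to \Omega$ with $F(\infty)=0$. We will see that $|\nabla u(0)|/|\Omega|^{1/2}$ depends in a simple way on the height $\rho = \im F|_{\R}$ of the boundary curve: it equals
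$$ J(\rho) = \frac{\|\rho\|_2^2}{2\, \|\rho\|_1 \, \E(\rho)^{1/2}}.$$
We then forget that $F$ is injective and that $\Omega$ is convex, and keep only the condition $\rho \geq 0$. What remains is a Nash inequality for $\Lambda$.

\begin{proposition}[Sharp Nash inequality]
Every nonzero $\rho \geq 0$ in $L^1(\R) \cap H^{1/2}(\R)$ satisfies $J(\rho) \leq c_*$. Equality holds if and only if $\rho(x) = a \rho_*(bx + x_0)$ with $a,b>0$ and $x_0 \in \R$.
\end{proposition}

For the ordinary Laplacian, the sharp Nash inequality is due to Carlen and Loss \cite{CL} (see \cite{BDS} for a variational proof). Their extremizers are also compactly supported and built from an eigenfunction. We are not aware of an earlier statement for $\Lambda$. The remaining point is that nothing was lost by dropping the constraints: the holomorphic function belonging to $\rho_*$ is injective and has convex image. We prove this with the sliding method of Berestycki and Nirenberg \cite{BN}. Our argument is two-dimensional and does not address the perimeter constraint considered in \cite{BBN, BFM, huang}.

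\section{Preliminary Observations}

\subsection{Notation and standard facts.}
We write $\E(f,g)$ for the bilinear form of $\E$. For real $f \in L^p(\R)$, $1 \leq p < \infty$, and $z \in \HH$, let
$$ \Ca f(z) = \frac{1}{\pi} \int_{\R} \frac{f(t)}{t-z}\, dt,$$
so that $\im \Ca f$ is the Poisson integral of $f$. We use the following classical facts.
\begin{enumerate}
\item For $f \in L^2$, we have $\int_{\HH} |(\Ca f)'|^2 = \E(f)$. If $f \in H^1(\R)$, then $(\Ca f)' = \Ca (f')$, and this function has boundary values $-\Lambda f + i f'$.
\item For $1<p<\infty$, $\Ca$ maps $L^p$ into the Hardy space $\mathcal{H}^p$ of $\HH$, and every $\Phi \in \mathcal{H}^p$ satisfies $\Phi = \Ca(\im \Phi|_{\R})$.
\item (Privalov) If $f \in C^{0,\alpha}(\R)$ has compact support and $0<\alpha<1$, then $\Ca f \in C^{0,\alpha}(\overline{\HH})$.
\item $C_c^{\infty}(-1,1)$ is dense in $V$, and $H^{1/2}(\R)$ embeds compactly in $L^2_{\rm loc}(\R)$.
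\end{enumerate}

\subsection{From domains to functions on the line.}
Call a bounded simply connected domain $D \subset \HH$ \emph{admissible} if $0 \in \partial D$ and, near $0$, $D$ is the region above the graph of a real-analytic function. Its torsion function is continuous on $\overline{D}$ and smooth up to the boundary near $0$, and its gradient at $0$ points vertically upwards.

\begin{lemma}\label{dict}
Let $D$ be admissible with torsion function $u$. Let $F: \HH \to D$ be a conformal bijection with $F(\infty) = 0$, and let $\rho \geq 0$ be the boundary function of $\im F$. Then $\rho \in L^1 \cap H^{1/2}$, $F = \Ca \rho$, and
$$ |D| = \E(\rho), \qquad |\nabla u(0)| = \frac{\|\rho\|_2^2}{2 \|\rho\|_1}.$$
In particular, $|\nabla u(0)| = J(\rho)\, |D|^{1/2}$.
\end{lemma}

\begin{proof}
By Schwarz reflection, $F$ is holomorphic and injective near $\infty$, so $F(z) = -a/z + O(|z|^{-2})$ with $a \neq 0$. Since $\im F > 0$ in $\HH$, the number $a$ is real and positive. Thus $\rho$ is bounded and $\rho(x) = O(x^{-2})$. The bounded harmonic function $\im F$ is the Poisson integral of $\rho$, and both $F$ and $\Ca \rho$ vanish at $i\infty$. Hence $F = \Ca \rho$ and $|D| = \int_{\HH}|F'|^2 = \E(\rho)$.

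The function $u(p) + (\im p)^2/2$ is bounded and harmonic in $D$. Its composition with $F$ has boundary values $\rho^2/2$, and therefore
$$ u \circ F = \tfrac12 \im \Ca(\rho^2) - \tfrac12 (\im F)^2.$$
As $y \to \infty$, dominated convergence gives
$$ u(F(iy)) = \frac{\|\rho\|_2^2 + o(1)}{2\pi y} \qquad \mbox{and} \qquad F(iy) = \frac{i\|\rho\|_1 + o(1)}{\pi y}.$$
The quotient $u(F(iy))/|F(iy)|$ tends to $|\nabla u(0)|$, and the claim follows.
\end{proof}

Huang \cite{huang} expresses $|\nabla u(0)|$ through an area integral of $|F'|^2$ against a Poisson kernel. Lemma \ref{dict} is a boundary version of his formula, related to it as in the theory of the local Dirichlet integral \cite{RS}. Adding $(\im p)^2/2$ to $u$ is also the starting point of the numerics in \cite{HS}.

\subsection{The odd ground state.}
The next lemma is known. Ba\~nuelos and Kulczycki \cite{BK} showed that $\psi$ is the second eigenfunction of the Cauchy process in $(-1,1)$; see also \cite{KKMS}. We include the short proof of the part that we need.

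\begin{lemma}\label{eig}
The minimum $\lambda$ is attained. The minimizer $\psi$ is unique up to a factor, has one sign on $(0,1)$, and satisfies $\E(\psi, \varphi) = \lambda \int \psi \varphi$ for all $\varphi \in V$.
\end{lemma}

\begin{proof}
Existence follows from compactness. The equation is the Euler--Lagrange equation for odd $\varphi$, and both sides vanish for even $\varphi$. Let $f \in V$ be odd and let $\tilde f = \operatorname{sgn}(x) |f|$. Folding the double integral onto the first quadrant gives
$$ \E(f) - \E(\tilde f) = \frac{2}{\pi} \int_0^1 \!\! \int_0^1 \big( |f(x)f(y)| - f(x) f(y) \big) \left( \frac{1}{(x-y)^2} - \frac{1}{(x+y)^2} \right) dx\, dy.$$
This is positive unless $f$ has one sign on $(0,1)$. The minimizers, together with $0$, thus form a vector space on which $f \mapsto \int_0^1 f$ is injective. Hence this space is one-dimensional.
\end{proof}

\section{Proof of the Theorems}

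\subsection{Outline of the Argument.} The proof has three steps.
\begin{enumerate}
\item We show that $J$ has a maximizer and that the derivative of any maximizer is, up to symmetries, $-\psi$. This proves the Proposition.
\item We show that $\arg F_*'$ is monotone on $\R$. Hence $\Omega_*$ is convex.
\item We apply Lemma \ref{dict} to superlevel sets of $u$, which avoids any regularity assumption on $\partial \Omega$.
\end{enumerate}
The numerical bounds on $c_*$ are proved in \S 4 and are not used before.

\subsection{Part 1: The Nash inequality.}
Let $K$ be the supremum of $J$ over all nonzero $\rho \geq 0$ in $L^1 \cap H^{1/2}$. Splitting Plancherel's formula at $|\xi| = R$ gives $\|\rho\|_2^2 \leq R\|\rho\|_1^2/\pi + \E(\rho)/R$ for all $R>0$, so $K < \infty$. Translations and dilations of the variable preserve $\E$ and $J$, and multiplication by a positive constant preserves $J$.

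\begin{lemma}\label{comp}
Suppose that $0 \leq \rho_n(x) \leq 1/|x|$, $\|\rho_n\|_1 = 1$, $\E(\rho_n) \to 1$ and $J(\rho_n) \to K$. Then a subsequence converges in $L^2(\R)$ to a maximizer $\rho$ of $J$ with $\E(\rho) = 1$.
\end{lemma}

\begin{proof}
We have $\|\rho_n\|_2^2 \to 2K$, so the sequence is bounded in $H^{1/2}$. Local compactness and the bound $1/|x|$ give a subsequence converging in $L^2(\R)$. By lower semicontinuity, the limit satisfies $\|\rho\|_1 \leq 1$ and $\E(\rho) \leq 1$. Since $\|\rho\|_2^2 = 2K$ and $J(\rho) \leq K$, both are equalities.
\end{proof}

\begin{proof}[Proof of the Proposition]
\emph{Step 1: existence and symmetry.} Since $x^{-2} = \int_0^{\infty} e^{-sx^2} ds$,
$$ \E(\rho) = \frac{1}{\pi} \int_0^{\infty} \left( \sqrt{\frac{\pi}{s}}\, \|\rho\|_2^2 - \iint \rho(x) e^{-s(x-y)^2} \rho(y)\, dx\, dy \right) ds.$$
By the Riesz inequality and its strict form \cite[Theorems 3.7 and 3.9]{LL}, the double integral strictly increases under symmetric decreasing rearrangement, unless $\rho$ is a translate of its rearrangement. So there is a maximizing sequence of symmetric decreasing functions. We normalize it by $\E(\rho_n) = \|\rho_n\|_1 = 1$, and Lemma \ref{comp} produces a maximizer. It also follows that every maximizer is a translate of a symmetric decreasing function. From now on, $\rho$ is any symmetric decreasing maximizer, and
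\begin{equation}\label{kh}
\kappa = \frac{2\E(\rho)}{\|\rho\|_2^2}, \qquad h = \frac{\|\rho\|_2^2}{2\|\rho\|_1}, \qquad \mbox{so that} \qquad K^2 = \frac{h}{\kappa \|\rho\|_1}.
\end{equation}

\emph{Step 2: the equation.} Let $\varphi \in L^1 \cap H^{1/2}$ satisfy $\rho + \varphi \geq 0$. The right derivative of $\log J(\rho + t \varphi)$ at $t=0$ is nonpositive, which means that
\begin{equation}\label{VI}
\E(\rho, \varphi) \geq \kappa \int_{\R} (\rho - h) \varphi \, dx.
\end{equation}
Take $\varphi = \rho(\cdot + s) - \rho$. Then $\int \varphi = 0$, $\E(\rho, \varphi) = -\E(\varphi)/2$ and $\int \rho \varphi = - \|\varphi\|_2^2/2$. So \eqref{VI} reads $\E(\varphi) \leq \kappa \|\varphi\|_2^2$, that is,
$$ \int_{\R} (|\xi| - \kappa) \sin^2(s\xi/2)\, |\widehat \rho(\xi)|^2 d\xi \leq 0.$$
We divide by $s^2$ and let $s \to 0$. Fatou's lemma gives
$$ \int_{|\xi|>\kappa} (|\xi| - \kappa)\, \xi^2 |\widehat \rho|^2 d\xi \leq \int_{|\xi|<\kappa} (\kappa - |\xi|)\, \xi^2 |\widehat \rho|^2 d\xi < \infty.$$
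Thus $\rho \in H^{3/2}(\R)$. In particular, $\rho' \in L^6$ and $\rho \in C^{0,5/6}$. The set $\{\rho>0\}$ is an open interval $I$ centered at $0$. Small multiples of any $\varphi \in C_c^{\infty}(I)$, of either sign, are allowed in \eqref{VI}, so $\Lambda \rho = \kappa(\rho - h)$ on $I$. As $\rho$ and $\Lambda \rho$ are in $L^2$ and $h>0$, the interval is bounded. After a dilation, $I = (-1,1)$ and
\begin{equation}\label{EL}
\Lambda \rho = \kappa (\rho - h) \qquad \mbox{on}~(-1,1).
\end{equation}

\emph{Step 3: regularity of $F = \Ca \rho$.} Take the branch of $\sqrt{z^2-1}$ in $\HH$ that is asymptotic to $z$. It equals $i\sqrt{1-x^2}$ on $(-1,1)$ and is real on the rest of $\R$. Its reciprocal lies in $\mathcal{H}^r$ for $1<r<2$, and $F' \in \mathcal{H}^6$. By H\"older's inequality,
$$ \Phi(z) = \frac{F'(z) - \kappa h}{\sqrt{z^2-1}}$$
belongs to $\mathcal{H}^{6/5}$. Since $F' = -\Lambda \rho + i \rho'$ on $\R$, equation \eqref{EL} shows that $\im \Phi = \kappa \omega$ on $\R$, where $\omega = \rho/\sqrt{1-x^2}$ on $(-1,1)$ and $\omega = 0$ elsewhere. Therefore
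\begin{equation}\label{rep}
F'(z) = \kappa h + \kappa \sqrt{z^2-1}\; \Ca \omega(z).
\end{equation}
Because $\rho(\pm 1) = 0$, the property $\rho \in C^{0,\alpha}$ with $1/2 < \alpha \leq 1$ implies $\omega \in C^{0,\alpha - 1/2}$. With $\alpha = 5/6$, Privalov's theorem shows that $F'$ is continuous on $\overline{\HH}$. So $\rho$ is Lipschitz, and with $\alpha = 1$ we find that $F'$ is locally $C^{0,1/2}$ on $\overline{\HH}$.

In terms of $F$, equation \eqref{EL} says that
\begin{equation}\label{BC}
\re (F' - i \kappa F) = \kappa h \qquad \mbox{on}~(-1,1).
\end{equation}
(This way of writing the boundary condition comes from the theory of water waves; see \cite[\S 3]{KKMS}.) By Schwarz reflection, $F' - i\kappa F = e^{i\kappa z}(e^{-i\kappa z} F)'$ extends holomorphically across $(-1,1)$, and hence so does $F$.

\emph{Step 4: identification.} The function $\phi = -\rho'$ is odd, belongs to $V \setminus \{0\}$, and is nonnegative on $(0,1)$. Its Poisson integral $-\im F'$ is therefore positive in the quadrant $\{x>0,\, y>0\}$. If $\phi(x_0) = 0$ for some $x_0 \in (0,1)$, then Hopf's lemma gives $\partial_y \im F'(x_0) < 0$. This is impossible, because $\partial_y \im F' = \re F'' = \kappa \phi$ on $(-1,1)$ by \eqref{BC}. Thus $\phi > 0$ on $(0,1)$.

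Differentiating \eqref{EL} gives $\E(\phi, \varphi) = \kappa \int \phi \varphi$ for $\varphi \in C_c^{\infty}(-1,1)$, hence for all $\varphi \in V$. With $\varphi = \psi$ and Lemma \ref{eig} we get $(\kappa - \lambda) \int \phi \psi = 0$. The integral is positive, so $\kappa = \lambda$ and $\phi$ is a positive multiple of $\psi$. Hence $\rho$ is a multiple of $\rho_*$, and we may take $\rho = \rho_*$. Letting $z \to i\infty$ in \eqref{rep} and integrating by parts, we obtain
$$ h = \frac{1}{\pi} \int_{-1}^1 \frac{\rho_*(x)\, dx}{\sqrt{1-x^2}} = \frac{1}{\pi} \int_{-1}^1 \psi(x) \arcsin x \, dx.$$
Since $\|\rho_*\|_1 = \int_{-1}^1 \psi(x)\, x\, dx$, formula \eqref{kh} gives $K = c_*$.
\end{proof}

\subsection{Part 2: The extremal domain is convex.}
In this subsection $\rho = \rho_*$, $F = F_*$ and $\kappa = \lambda$. By Step 4 and symmetry, $\im F' > 0$ in $\{x<0,\, y>0\}$ and on $(-1,0)$, while $\im F' < 0$ in $\{x>0,\, y>0\}$ and on $(0,1)$. At the remaining points of $\overline{\HH}$, the function $F'$ is real:
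\begin{align*}
F'(iy) &= -\frac{1}{\pi} \int_{-1}^1 \frac{t\, \psi(t)}{t^2+y^2}\, dt < 0 \quad (y>0), & F'(0) &= \lambda(h - \rho(0)) < 0,\\
F'(x) &= \frac{1}{\pi} \int_{-1}^1 \frac{\rho(t)}{(t-x)^2}\, dt > 0 \quad (|x|>1), & F'(\pm 1) &= \lambda h > 0.
\end{align*}
Here we used that $h \leq \rho(0)/2$ by \eqref{kh}. Hence $F'$ has no zeros in $\overline{\HH}$. There is a continuous branch $\theta = \arg F' : \overline{\HH} \to [0, 2\pi]$, harmonic in $\HH$, with $\theta(0) = \pi$ and
\begin{equation}\label{theta}
\begin{aligned}
\theta &= 0 ~\mbox{ on } (-\infty,-1], \qquad & 0 &< \theta < \pi ~\mbox{ on } (-1,0),\\
\theta &= 2\pi ~\mbox{ on } [1,\infty), & \pi &< \theta < 2\pi ~\mbox{ on } (0,1).
\end{aligned}
\end{equation}
It is smooth across $(-1,1)$. Differentiating \eqref{BC} and using $F''/F' = \theta_y + i \theta_x$ gives
\begin{equation}\label{oblique}
\theta_y \cos \theta = (\theta_x - \lambda) \sin \theta \qquad \mbox{on}~(-1,1).
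\end{equation}
This condition does not involve $x$ explicitly, so we can compare $\theta$ with its translates.

\begin{lemma}\label{slide}
We have $\theta_x > 0$ on $(-1,1)$.
\end{lemma}

\begin{proof}
For $0 < s \leq 2$, let
$$ v_s(z) = \theta(z+s) - \theta(z), \qquad m(s) = \min_{-1 \leq x \leq 1-s} v_s(x).$$
By \eqref{theta}, $v_s \geq 0$ on $\R \setminus [-1,1-s]$, and $v_s>0$ at $-1$ and at $1-s$. The function $m$ is continuous and $m(2) = 2\pi$. We claim that $m$ has no zero.

Suppose that $m(s) = 0$. Then $v = v_s$ is bounded and harmonic in $\HH$, with nonnegative boundary values that are not all zero. So $v>0$ in $\HH$. Moreover, $v(x_0) = 0$ for some $x_0 \in (-1,1-s)$. At this point $v_x = 0$, and $v_y > 0$ by Hopf's lemma. Thus $\theta$ and $\theta_x$ take the same values at $x_0$ and $x_0+s$, while $\theta_y$ does not. By \eqref{oblique}, $\cos \theta = 0$ at both points. Since $\re F' = \lambda(h - \rho)$ on $(-1,1)$, it follows that
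$$ \rho(x_0) = \rho(x_0+s) = h.$$
The common value of $\theta$ is $\pi/2$ or $3\pi/2$. By \eqref{theta}, the two points lie both in $(-1,0)$ or both in $(0,1)$. But $\rho$ is strictly monotone on each of these intervals, a contradiction.

Hence $m>0$ on $(0,2]$, and so $v_s>0$ in $\HH$ for all these $s$. Letting $s \to 0$, we see that the harmonic function $\theta_x$ is nonnegative in $\HH$. It is not identically zero, so it is positive there. Suppose that $\theta_x(x_0) = 0$ with $x_0 \in (-1,1)$. Then $\theta_{xx}(x_0) = 0$, and $\theta_{xy}(x_0)>0$ by Hopf's lemma. Differentiating \eqref{oblique} gives $\theta_{xy} \cos \theta = 0$ at $x_0$, so $\cos \theta(x_0) = 0$. Now \eqref{oblique} itself gives $\theta_x(x_0) = \lambda$, a contradiction.
\end{proof}

Near $\infty$, $F$ is a holomorphic function of $w = -1/z$ with $F = \pi^{-1}\|\rho\|_1 w + O(w^2)$. So $F$ restricted to $\R \cup \{\infty\}$ is a closed regular $C^{1,1/2}$ curve. By \eqref{theta} and Lemma \ref{slide}, its tangent turns monotonically through a total angle of $2\pi$. Such a curve is simple and bounds a convex domain. By the argument principle, $F$ maps $\HH$ conformally onto that domain, which is therefore $\Omega_*$.

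The symmetry of $\Omega_*$ follows from $F(-\bar z) = -\overline{F(z)}$. The set $\{|x| \geq 1\} \cup \{\infty\}$ is mapped onto a real segment centered at $F(\infty) = 0$. The interval $(-1,1)$ is mapped onto an analytic arc with curvature $\theta_x/|F'| > 0$. Finally,
$$\Ca \omega(1) = -\frac{1}{\pi}\int_{-1}^1 \frac{\omega(t)}{1-t}\, dt < 0,$$
so \eqref{rep} shows that $2\pi - \theta(x)$ is comparable to $\sqrt{1-x}$ as $x \uparrow 1$. Since $F'(1) \neq 0$, the tangent direction at $F(1)$ is not H\"older continuous in arclength with any exponent above $1/2$. This proves Theorem \ref{shape} apart from its last sentence.

\subsection{The Main Argument.}
We now prove Theorem \ref{main} and finish Theorem \ref{shape}. Let $\Omega$ be bounded and convex, and let $p \in \Omega$ satisfy $\nabla u(p) \neq 0$. By the theorem of Makar-Limanov \cite{makar}, $\sqrt{u}$ is concave, so $D_p = \{u > u(p)\}$ is convex. Its torsion function is $u - u(p)$, and its boundary is analytic near $p$. Hence there is a rigid motion $T_p$ with $T_p\, p = 0$ such that $T_p D_p$ is admissible. Lemma \ref{dict} and the Proposition give
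\begin{equation}\label{point}
|\nabla u(p)| \leq c_* |D_p|^{1/2} \leq c_* |\Omega|^{1/2}.
\end{equation}
This is the inequality of Theorem \ref{main}. The domain $\Omega_*$ is convex and admissible, and Lemma \ref{dict} with $F = F_*$ shows that its torsion function satisfies $|\nabla u(0)| = c_* |\Omega_*|^{1/2}$. So equality holds for $\Omega_*$, and by scaling for all similar domains.

Conversely, suppose that $|\Omega| = 1$ and $|\nabla u(p_n)| \to c_*$ for some points $p_n \in \Omega$. Write $D_n = D_{p_n}$ and $T_n = T_{p_n}$, and let $\rho_n$ be the function that Lemma \ref{dict} associates with $T_n D_n$. By \eqref{point}, $\E(\rho_n) = |D_n| \to 1$ and $J(\rho_n) \to c_*$. The function $\rho_n$ is the height along a convex curve, traversed from a lowest point back to that point. So it is first nondecreasing and then nonincreasing. After composing the conformal map with an affine automorphism of $\HH$, we may assume that $\rho_n$ is maximal at $0$ and $\|\rho_n\|_1 = 1$. Then $\rho_n(x) \leq 1/|x|$.

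By Lemma \ref{comp} and the Proposition, a subsequence converges in $L^2$ to a function $\rho(x) = a\rho_*(bx+x_0)$ with $\E(\rho) = 1$. We may also assume that $p_n \to p \in \overline{\Omega}$ and that $T_n$ converges to a rigid motion $T$ with $Tp = 0$. For each $z \in \HH$ we have $\Ca \rho_n(z) \in T_n \Omega$ and
$$ \Ca \rho_n(z) \to \Ca \rho(z) = a F_*(bz+x_0).$$
Hence $a\Omega_* \subset T \overline{\Omega}$. Both sets are convex and have area $1$, so $T\Omega = a \Omega_*$. This settles the case of equality.

If $\Omega$ is itself the dilate of $\Omega_*$ with area $1$, then $T$ maps $\Omega$ to itself. It therefore fixes the midpoint $0$ of the only segment in $\partial \Omega$, and so $p = 0$. This is the last claim of Theorem \ref{shape}. \qed

\subsection{The two consequences.}

\begin{proof}[Proof of Theorem \ref{life}]
Assume first that $\Omega$ is simply connected and $\overline{\Omega} \subset \HH$. Then $u(p)/\im p$ attains its maximum $M>0$ at some $q \in \Omega$. We have $\nabla u(q) = (0,M)$, and $u(p) > u(q)$ implies $\im p > \im q$. Let $D$ be the component of $\{u>u(q)\}$ that has $q$ on its boundary. It is simply connected, by the minimum principle for the superharmonic function $u$. So $D - q$ is admissible, and Lemma \ref{dict} and the Proposition give $M \leq c_* |\Omega|^{1/2}$, as required.

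The general case follows by Steiner symmetrization, which is also used in \cite{BBN}. We may assume that $\re p = 0$. By exhaustion, we may also assume that $\Omega$ is a finite union of open axis-parallel rectangles with $\overline{\Omega} \subset \HH$. Let $S$ arise from $\Omega$ by replacing each horizontal slice with the centered interval of the same length. The Brascamp--Lieb--Luttinger inequality \cite{BLL} states that $\int_{\R^n} \prod_j f_j(\ell_j(x))\, dx$, for linear forms $\ell_j$ and functions $f_j \geq 0$, does not decrease when every $f_j$ is replaced by its symmetric decreasing rearrangement. We apply it to the horizontal coordinate of the Brownian motion $W$, conditionally on the vertical one, and obtain
$$ \mathbb{P}_p(W_{t_1}, \dots, W_{t_n} \in \Omega) \leq \mathbb{P}_p(W_{t_1}, \dots, W_{t_n} \in S).$$
Let $U$ be the open $\varepsilon$-neighborhood of $S$. Letting the times become dense in $[0,t]$ gives $\mathbb{P}_p(\tau_{\Omega} > t) \leq \mathbb{P}_p(\tau_U > t)$. The horizontal slices of $U$ are centered intervals, so its components are simply connected. For small $\varepsilon$, the first case gives $\mathbb{E}_p \tau_{\Omega} \leq 2c_* |U|^{1/2} \im p$, and $|U| \to |\Omega|$ as $\varepsilon \to 0$. The choice $\Omega = \Omega_*$, $p = iy$, $y \to 0$ shows that the constant is optimal.
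\end{proof}

\begin{proof}[Proof of Theorem \ref{HH}]
We follow \cite{HS, NP}. Let $g \geq 0$ be the harmonic function with the same boundary values as $f$, so that $f \leq g$. For small $s>0$, the set $\Omega_s = \{u>s\}$ is smooth and convex, and Green's formula gives
$$ \int_{\Omega_s} g \, dx = \int_{\partial \Omega_s} g\, |\nabla u|\, d\sigma \leq c_* |\Omega|^{1/2} \int_{\partial \Omega_s} g \, d\sigma.$$
The inequality follows as $s \to 0$. On the $C^{1,1/2}$ domain $\Omega_*$ we have $u \in C^1(\overline{\Omega_*})$, so the identity holds with $s=0$. Boundary data concentrating at the origin show that $c_*$ is optimal.
\end{proof}

\section{The Numerical Value of the Constant}

It remains to prove the bounds on $c_*$ in Theorem \ref{main}. A six-term approximation of $\psi$ with an error estimate is enough, and the arithmetic can be checked with a pocket calculator.

\subsection{The approach.}
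Define odd functions $e_k$, $k \geq 1$, by $e_k(\cos t) = \sin 2kt$ for $0<t<\pi$ and $e_k = 0$ outside $(-1,1)$. In the variable $\zeta$ given by $z = (\zeta + 1/\zeta)/2$, $|\zeta|>1$, the Poisson integral of $e_k$ is $-\im \zeta^{-2k}$. Hence $e_k \in V$ and $\Lambda e_k(\cos t) = 2k \sin (2kt)/\sin t$. So
$$ \E(e_k, f) = 2k \int_0^{\pi} f(\cos t) \sin 2kt \, dt \quad (f \in V), \qquad \E(e_j, e_k) = \pi k\, \delta_{jk}.$$
The $L^2$ products $B_{jk} = \int e_j e_k\, dx$ are
$$ B_{jk} = \int_0^{\pi} \sin 2jt \, \sin 2kt \, \sin t \, dt = \frac{-16jk}{\big(4j^2 - (2k+1)^2\big)\big(4j^2-(2k-1)^2\big)}.$$
Since $0 \leq \sin t \leq 1$, we have $0 \leq B \leq \pi/2$ as an operator on $\ell^2$.

The function $\psi$ is continuous and odd, so $\psi(\cos t) = \sum b_k \sin 2kt$ with $b \in \ell^2$. As $\int \psi\, x\, dx = \pi b_1/4$ is positive, we may normalize $b_1 = 1$. Put $\mu = \pi/\lambda$ and $N = \operatorname{diag}(1,2,3,\dots)$. Testing the eigenvalue equation with the $e_j$ gives
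\begin{equation}\label{sys}
Bb = \mu N b;
\end{equation}
in particular $Nb \in \ell^2$. Furthermore,
$$ \int_{-1}^1 e_k(x) \arcsin x \, dx = \int_0^{\pi} \Big(\frac{\pi}{2} - t\Big) \sin 2kt \, \sin t \, dt = \frac{8k}{(4k^2-1)^2} =: s_k,$$
so \eqref{cstar} becomes $c_*^2 = 4\mu \pi^{-3} \sum s_k b_k$. We eliminate $b_2$ using the first row of \eqref{sys}, which is $\mu = \sum B_{1k} b_k$. The numbers
$$ w_k = s_k + \frac{7}{30} B_{1k} = \frac{256\, k\, (k^2-4)}{15\, (4k^2-1)^2 (4k^2-9)}$$
satisfy $w_1 = 256/225$ and $w_2 = 0$, and thus
\begin{equation}\label{cform}
c_*^2 = \frac{4\mu}{\pi^3} \left( \frac{256}{225} - \frac{7\mu}{30} + \eta \right), \qquad \eta = \sum_{k \geq 3} w_k b_k.
\end{equation}

\subsection{Details.}
We approximate $\mu$ and $b$ by $\mu_0 = 1.140425$ and
$$ \beta = (1,\; -0.24385,\; 0.01192,\; -0.00213,\; -0.00066,\; -0.00035,\; 0,\; 0, \dots).$$
Let $L = \mu_0 N - B$ and $r = -L\beta$. With an error of less than $0.01$ in each entry,
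$$ 10^6\, (r_1, \dots, r_7) \approx (-0.66,\; -3.44,\; -2.29,\; -12.72,\; 9.80,\; 37.47,\; -1307.14).$$
It follows that $10^{-7} < \langle r, \beta \rangle < 2 \cdot 10^{-7}$. In particular, $\langle B\beta, \beta \rangle > \mu_0 \langle N \beta, \beta \rangle$, and the test function $\sum \beta_k e_k$ in the definition of $\lambda$ shows that $\mu > \mu_0$.

For $k \leq 6$, the sequence $-j^3 B_{jk}$, $j \geq 8$, decreases to $k$. Bounding each term by its value at $j=8$ or by its limit, according to the sign of $\beta_k$, we get
$$ 0 < -j^3 r_j < 0.59 \qquad \mbox{for}~j \geq 8.$$
Let $d_j = \mu_0 j - \pi/2$, which is positive for $j \geq 2$. We have $d_j \geq 0.94 j$ for $j \geq 8$. For $j \geq 6$ we have $d_j \geq 0.87 j$ and $0< w_j \leq 0.28 j^{-3}$. Evaluating the initial terms and using $\sum_{j \geq n} j^{-7} \leq \frac16 (n - \frac12)^{-6}$ for the tails gives
$$ R^2 := \sum_{j \geq 2} \frac{r_j^2}{d_j} < 6.2 \cdot 10^{-7}, \qquad \sum_{j \geq 3} \frac{w_j^2}{d_j} < 3.9 \cdot 10^{-5}, \qquad \sum_{j \geq 2} \frac{j^2 \beta_j^2}{d_j} < 1.$$

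Let $\gamma = b - \beta$ and $X^2 = \sum_{j \geq 2} d_j \gamma_j^2$. Since $\gamma_1 = 0$ and $B \leq \pi/2$, we have $\langle L\gamma, \gamma \rangle \geq X^2$ and $|\langle r, \gamma \rangle| \leq RX$. By \eqref{sys} and $\langle Nb, b \rangle \geq 1$,
$$ \mu - \mu_0 \leq -\langle Lb, b \rangle = \langle r, \beta \rangle + 2 \langle r, \gamma \rangle - \langle L\gamma, \gamma \rangle \leq \langle r, \beta \rangle + R^2 < 10^{-6}.$$
Thus $1.140425 < \mu < 1.140426$, and $\lambda = 2.75475\dots$ Using \eqref{sys} again,
$$ X^2 \leq \langle (\mu N - B) \gamma, \gamma \rangle = \langle r - (\mu - \mu_0) N \beta, \gamma \rangle \leq (R + 10^{-6})\, X,$$
so $X < 8 \cdot 10^{-4}$. By the Cauchy--Schwarz inequality,
$$ \Big| \eta - \sum_{k=3}^6 w_k \beta_k \Big| \leq \sqrt{3.9 \cdot 10^{-5}}\; X < 5 \cdot 10^{-6}.$$
The finite sum equals $0.0000825\dots$, and hence $0.0000775 < \eta < 0.0000876$. In these ranges, the right-hand side of \eqref{cform} is increasing in $\mu$ and in $\eta$. Evaluating it at the endpoints gives
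$$ 0.12825433 < c_*^2 < 0.12825593,$$
and therefore $0.3581261 < c_* < 0.3581284$. \qed

\end{document}
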